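\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Sharp Stability of Gaussian Minimal Bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose $m\leq n+1$ sets of prescribed Gaussian volumes partition $\R^{n}$, and their total Gaussian surface area exceeds the minimum by $\delta$. We show that the sets are within $O(\sqrt{\delta})$ of the cones over a regular simplex, both in Gaussian measure and in the $L_2$ distance between unit normals. The result is unconditional, it holds for all $m$ and all volumes, and its constants do not depend on $n$. The exponent of $\delta$ is optimal. If $a_*$ is the smallest volume, the squared distance between the normals is at most $C\delta a_*^{-1}\log(1/a_*)$. For an even number of equal volumes, this bound is optimal up to the universal constant $C$. The proof uses the heat flow, and it needs no regularity theory for penalized minimizers.
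\end{abstract}
\maketitle

\section{Introduction}

Milman and Neeman \cite{MN} proved that the cones over a regular simplex have the least Gaussian surface area among partitions of $\R^n$ into $m\leq n+1$ sets of given Gaussian volumes. This paper concerns the partitions that nearly attain the minimum. For two sets, dimension-free estimates were found by Mossel and Neeman \cite{MoN} and by Eldan \cite{Eld}, and the sharp estimate is due to Barchiesi, Brancolini and Julin \cite{BBJ}. Heilman \cite{Hei} took up the case $m\geq3$. His stability statement is conditional on a conjecture when $m>3$, and its constant is unspecified when $m>4$. It gives a bound on the symmetric difference only for three equal volumes, with exponent $4$. We prove the estimate with the optimal exponent $2$, for every number of sets and all volumes.

For Lebesgue measure, sharp stability is known for double bubbles, by \cite{CLM} in the plane and by \cite{Zha} in all dimensions. There the constant must depend on the dimension.

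We now fix some notation. Throughout, $2\leq m\leq n+1$. We write $\gamma(x)=(2\pi)^{-n/2}e^{-|x|^2/2}$, and we use the same letter for the Gaussian measure. A \textbf{partition} $\Omega=(\Omega_1,\ldots,\Omega_m)$ consists of disjoint measurable sets covering $\R^n$, up to null sets. Its volumes and moments are
$$a_i=\gamma(\Omega_i)>0,\qquad a_*=\min_i a_i,\qquad z_i=z_i(\Omega)=\int_{\Omega_i}x\,\gamma(x)dx.$$
If the sets have locally finite perimeter, let $\Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$, where $\partial^*$ is the reduced boundary, and let $N_{ij}$ be the unit normal of $\Sigma_{ij}$ directed out of $\Omega_i$. The Gaussian surface area of $\Omega$ is
$$P(\Omega)=\sum_{i<j}\int_{\Sigma_{ij}}\gamma(x)dx,$$
where $dx$ on a hypersurface means surface measure. For all other partitions, $P(\Omega)=\infty$.

\subsection{The Gaussian Multi-Bubble Theorem and its Stability}

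Let $\V$ be the set of lists $v=(v_1,\ldots,v_m)$ of vectors in $\R^n$ with $\sum_iv_i=0$ and $|v_i-v_j|=1$ for all $i\neq j$. For $v\in\V$ and $\lambda\in\R^m$, the sets
\begin{equation}\label{cones}
S_i(v,\lambda)=\{x\in\R^n\colon \ip{v_i}{x}+\lambda_i=\max_j(\ip{v_j}{x}+\lambda_j)\}
\end{equation}
are translated cones over a regular simplex. We call $S(v,\lambda)$ a \textbf{simplicial partition}. Given positive volumes $a=(a_1,\ldots,a_m)$ with sum $1$, there is a unique $\lambda=\lambda(a)$ with $\sum_i\lambda_i=0$ such that $S(v,\lambda)$ has volumes $a$. Neither $\lambda(a)$ nor $I(a):=P(S(v,\lambda(a)))$ depends on $v$ or $n$.

\begin{theorem}[\textbf{Gaussian Multi-Bubble Theorem}, \cite{MN}]\label{mn}
Every partition $\Omega$ with volumes $a$ satisfies $\delta(\Omega):=P(\Omega)-I(a)\geq0$.
\end{theorem}

Following \cite{BBJ,Hei}, we add to $P$ a term that is largest at the minimizers. Our choice is
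$$M(\Omega)=\max_{v\in\V}\sum_{i=1}^m\ip{z_i(\Omega)}{v_i}.$$
When $m=2$, this is the length of $z_1$. In general $M(\Omega)\leq I(a)$, with equality exactly for simplicial partitions (Lemma \ref{bathtub}).

\begin{prob}[\textbf{Penalized Multi-Bubble Problem}]\label{prob}
Fix $\epsilon\geq0$ and volumes $a$. Minimize $P(\Omega)+\epsilon M(\Omega)$ over all partitions with volumes $a$.
\end{prob}

Below, $c$ and $C$ denote positive universal constants, which may change from line to line. They never depend on $n$, $m$ or $a$.

\begin{theorem}[\textbf{Main Theorem}]\label{main}
There is a universal $c>0$ such that every partition $\Omega$ with volumes $a$ satisfies
\begin{equation}\label{maineq}
P(\Omega)-I(a)\geq\frac{c\,a_*}{\log(1/a_*)}\,\big(I(a)-M(\Omega)\big).
\end{equation}
Consequently, if $0\leq\epsilon<c\,a_*/\log(1/a_*)$, then the minimizers of Problem \ref{prob} are exactly the simplicial partitions with volumes $a$.
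\end{theorem}

\begin{theorem}[\textbf{Main Corollary, Sharp Stability}]\label{stab}
Let $\Omega$ be a partition with volumes $a$ and $P(\Omega)<\infty$. Let $v\in\V$ attain $M(\Omega)$, and let $S=S(v,\lambda(a))$. Then
\begin{align}
\sum_{i<j}\int_{\Sigma_{ij}}|N_{ij}-(v_j-v_i)|^2\gamma(x)dx&\leq C\,\frac{\log(1/a_*)}{a_*}\,\delta(\Omega),\label{normals}\\
\Big(\sum_{i=1}^m\gamma(\Omega_i\triangle S_i)\Big)^2&\leq C\sqrt{\log m}\;\frac{\log(1/a_*)}{a_*}\,\delta(\Omega).\label{measure}
\end{align}
\end{theorem}

\begin{theorem}[\textbf{Optimality}]\label{opt}
\hfill
\begin{itemize}
\item[(i)] Fix $m$, $a$ and $n\geq\max(2,m-1)$. The exponent $2$ in \eqref{measure} cannot be lowered, for any choice of the constant and of the simplicial partition $S$ with volumes $a$.
\item[(ii)] Let $m\geq4$ be even. There is a partition with equal volumes such that
$$\delta(\Omega)\leq\frac{C}{m\sqrt{\log m}},\qquad P(\Omega)-M(\Omega)\geq c\sqrt{\log m}.$$
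Hence, for $a_*=1/m$, the constants in \eqref{maineq} and \eqref{normals} have the optimal order in $m$.
\end{itemize}
\end{theorem}

Part (ii) concerns bounds that are uniform in $m$. For a fixed $m$, the dependence on $a_*$ can be better, as it is for $m=2$ in \cite{BBJ}. We do not claim that the constant in \eqref{measure} has the optimal order, and we have not computed numerical values of $c$ and $C$.

\subsection{The Quadratic Penalty}

The penalty in \cite{Hei} is a multiple of $\sum_i|z_i-w|^2$ for a fixed vector $w$. Since $\sum_iz_i=0$, it differs from $\sum_i|z_i|^2$ by a constant. The Main Theorem of \cite{Hei} asserts that simplicial partitions minimize $P+\epsilon\sum_i|z_i|^2$, for an explicit $\epsilon$ when $m\leq4$, and for some $\epsilon=\epsilon(m,a)>0$ when $m\geq5$. For equal volumes we obtain a bound on $\epsilon$ for all $m$.

\begin{cor}[\textbf{Equal Volumes}]\label{equal}
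Let $\Omega$ be a partition and let $S$ be a simplicial partition, both with all volumes $1/m$. Then
$$0\leq\sum_{i=1}^m|z_i(S)|^2-\sum_{i=1}^m|z_i(\Omega)|^2\leq C(\log m)^{3/2}\,\delta(\Omega),$$
and the first inequality is strict unless $\Omega$ is simplicial. So, for $0\leq\epsilon<c(\log m)^{-3/2}$, the simplicial partitions are the only minimizers of $P+\epsilon\sum_i|z_i|^2$ with these volumes.
\end{cor}

The restriction to equal volumes is necessary. If $m\geq3$ and the volumes are not all equal, then no simplicial partition minimizes $P+\epsilon\sum_i|z_i|^2$ for any $\epsilon>0$; see Section \ref{secclose}. The statement in \cite{Hei} therefore needs a different penalty in that case, and Theorem \ref{main} supplies one.

\subsection{Method and Related Work}

We smooth the partition by the heat flow, obtaining a function $u$ with values in the probability simplex. The function $\lambda(u)$ is affine when $\Omega$ is simplicial. We show that $\delta(\Omega)$ controls a weighted norm of the Hessian of $\lambda(u)$, together with the distance of its gradient from a regular simplex. For $m=2$, this approach goes back to Bakry and Ledoux \cite{BL}. The Hessian remainder was found by Carlen and Kerce \cite{CK} and used for stability in \cite{MoN}, and the moment deficit was followed along the flow in \cite{Eld}.

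The spherical and Euclidean multi-bubble conjectures were recently proved by Wang \cite{Wan}, by Lu, Wang, Xia and Zhang \cite{LWXZ}, and by Xu \cite{Xu}. These papers derive a sharp first moment inequality on the sphere from concavity in the Gram matrix of the sites. They then use it to show that the perimeter deficit is a supersolution along conformal deformations. Section \ref{secvar} and identity \eqref{first} below are Gaussian counterparts of those two steps. In particular, the first inequality of Corollary \ref{equal}, which is the equal volume case of the conjecture assumed in \cite{Hei}, is the Gaussian form of their moment inequality. We need a remainder term in that inequality, so we give a direct Gaussian proof.

The main new step is the passage from the weighted estimates to a single simplex, with no loss in the exponent or in the order of the constant. The difficulty is that the weights degenerate where a coordinate of $u$ is small. We first control a median of the error, and we then recover its mean from a weighted isoperimetric inequality.

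\subsection{Organization}
\begin{itemize}
\item Section \ref{secpre} collects quoted results and estimates for simplicial partitions.
\item Sections \ref{secvar} and \ref{secheat} contain the second variation inequality and the heat flow estimates.
\item The simplex is constructed in Section \ref{secfind}.
\item Theorems \ref{main} and \ref{stab} and Corollary \ref{equal} are proven in Section \ref{secmain}.
\item Theorem \ref{opt} is proven in Section \ref{secopt}.
\end{itemize}

\section{Preliminaries and Notation}\label{secpre}

For a list $y=(y_1,\ldots,y_m)$ of numbers or vectors, put $y_{ij}=y_i-y_j$. For two lists of vectors, put $\ip zv=\sum_i\ip{z_i}{v_i}$. Let $\one=(1,\ldots,1)$ and $E=\one^\perp\subseteq\R^m$. For a symmetric $m\times m$ matrix $K$, put $K[ij]=\ip{K(e_i-e_j)}{e_i-e_j}$. The norm $|\cdot|$ of a matrix is the Hilbert--Schmidt norm, and $X$ is a standard Gaussian vector in $\R^n$.

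Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. For $0<p\leq1$, set
$$I_1(p)=\varphi(\Phi^{-1}(p)),\qquad\theta(p)=\sqrt{\log(e/p)},\qquad\omega(p)=p\,\theta(p).$$
Then $\theta$ decreases and $\omega$ increases, and the usual tail bounds give $c(1-p)\omega(p)\leq I_1(p)\leq\sqrt2\,\omega(p)$. If $g$ is standard normal and $Z$ is a random variable in $[0,1]$ with mean $p$, then rearrangement gives
\begin{equation}\label{level}
|\E gZ|\leq I_1(p)\leq\sqrt2\,\omega(p).
\end{equation}

Besides Theorem \ref{mn}, whose case $m=2$ is the Gaussian isoperimetric inequality, we quote three results.
\begin{itemize}
\item \textbf{Hypercontractivity and its reverse} \cite{Nel,Bor}. Let $B\subseteq\R^n$ have positive measure, let $0<t<1$, and let $u(x)=\E1_B(\sqrt t\,x+\sqrt{1-t}\,X)$. If $p\geq1$ or $p<0$, and if $1+t(p-1)>0$, then
\begin{equation}\label{hyper}
\E u(X)^p\leq\gamma(B)^{p/(1+t(p-1))}.
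\end{equation}
\item \textbf{The $L_1$ Poincar\'e inequality} \cite{Pis}. A smooth $\gamma$-integrable map $f$ from $\R^n$ to a Euclidean space satisfies
\begin{equation}\label{pisier}
\E|f(X)-\E f(X)|\leq\frac\pi2\,\E|\nabla f(X)|.
\end{equation}
\item \textbf{Schoenberg's theorem} \cite{Sch}. For $y_1,\ldots,y_m\in\R^n$, the matrix with entries $(|y_i|+|y_j|-|y_i-y_j|)/2$ is positive semidefinite.
\end{itemize}

If $P(\Omega)<\infty$, the divergence theorem gives $z_i=-\sum_{j\neq i}\int_{\Sigma_{ij}}N_{ij}\gamma$. So, for any list $y$ of vectors and any $v\in\V$,
\begin{equation}\label{div}
\ip zy=-\sum_{i<j}\int_{\Sigma_{ij}}\ip{N_{ij}}{y_{ij}}\gamma,\qquad
\sum_{i<j}\int_{\Sigma_{ij}}|N_{ij}+v_{ij}|^2\gamma=2\big(P(\Omega)-\ip zv\big).
\end{equation}

\subsection{Gaussian Maxima}

For a positive semidefinite $m\times m$ matrix $G$ and $b\in\R^m$, let
$$F_G(b)=\E\max_i(Z_i+b_i),\qquad Z\sim N(0,G).$$
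This function depends only on the restriction of the quadratic form $G$ to $E$, and $F_G(b+t\one)=F_G(b)+t$. Suppose $G$ is positive definite on $E$. We may then take $Z_i=\ip{v_i}{X}$ with $v_1,\ldots,v_m$ affinely independent, and define cells $S_i(v,b)$ by \eqref{cones}. Being a Gaussian convolution, $F_G(b)$ is smooth in $(G,b)$. For fixed $G$, its derivatives in $b$ of positive order are bounded. If $\Sigma_{ij}$ are the interfaces of $S(v,b)$, then
\begin{equation}\label{hess}
\partial_iF_G=\gamma(S_i),\qquad\nabla^2F_G(y,y)=\sum_{i<j}w_{ij}y_{ij}^2,\qquad w_{ij}:=\frac1{|v_{ij}|}\int_{\Sigma_{ij}}\gamma>0.
\end{equation}
For each $a$ in the open probability simplex, $F_G(b)-\ip ab$ is strictly convex and coercive on $E$. So $\nabla F_G$ is a diffeomorphism from $E$ onto that simplex. We always invert $\nabla^2F_G$ on $E$. For a symmetric matrix $K$, let $D_K=\operatorname{tr}(K\nabla^2)$, acting in the variable $b$. The heat equation says
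\begin{equation}\label{heat}
\frac{d}{d\tau}\Big|_{\tau=0}F_{G+\tau K}=\frac12D_KF_G=\frac12\sum_{i<j}w_{ij}K[ij].
\end{equation}

Simplicial partitions correspond to $F:=F_{\mathrm{Id}/2}$. If $u=\nabla F(\lambda)$ with $\lambda\in E$, we write $A_{ij}=A_{ij}(u)$ for $w_{ij}$. This is the Gaussian area of the interface between $S_i$ and $S_j$. Since $N_{ij}=-v_{ij}$ there, \eqref{div} gives
\begin{equation}\label{legendre}
I(u)=\sum_{i<j}A_{ij}=\ip{z(S)}v=F(\lambda)-\ip\lambda u,\qquad\text{hence}\qquad\nabla I(u)=-\lambda(u).
\end{equation}

\subsection{Estimates for Simplicial Partitions}

\begin{lemma}[\textbf{Interface Areas}]\label{areas}
Let $u=\nabla F(\lambda)$ and $u_*=\min_iu_i$. For distinct $i,j,k$, let $B_{ijk}=\partial_i\partial_j\partial_kF(\lambda)$.
\begin{itemize}
\item[(i)] $A_{ij}\geq c\min\big(u_i\omega(u_j),u_j\omega(u_i)\big)\geq c\,u_iu_j$.
\item[(ii)] $\partial_i^2F=\sum_{j\neq i}A_{ij}\leq2\omega(u_i)$. Also, $I(u)\leq\sum_i\omega(u_i)\leq\sqrt{\log(em)}$.
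\item[(iii)] The derivative of $A_{ij}$ with respect to $\lambda$ in the direction $y$ is
$$-\lambda_{ij}A_{ij}y_{ij}+\frac12\sum_{k\neq i,j}B_{ijk}(y_{ik}+y_{jk}).$$
Moreover $B_{ijk}\geq0$, and $|\lambda_{ij}|A_{ij}+\sum_{k\neq i,j}B_{ijk}\leq C\theta(u_*)A_{ij}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $g_1,\ldots,g_m$ be independent standard normals. Then $u_i$ is the probability of the event $U_i$ that $g_k+\sqrt2\lambda_k$ is largest for $k=i$. Put $r=\varphi/\Phi$, $r_k(t)=r(t-\sqrt2\lambda_k)$ and $H(t)=\prod_k\Phi(t-\sqrt2\lambda_k)$. Then
\begin{equation}\label{mills}
u_i=\int_\R r_iH,\qquad A_{ij}=-\frac{\partial u_i}{\partial\lambda_j}=\sqrt2\int_\R r_ir_jH.
\end{equation}
The function $r$ is strictly decreasing. It is log-concave, since $(\log r)''(t)=-\operatorname{Var}(g_1\mid g_1\leq t)$. Suppose $\lambda_i\leq\lambda_j$. Then both $r_i/r_j$ and $r_j$ are nonincreasing. Chebyshev's correlation inequality for the probability density $r_jH/u_j$ gives $\int r_ir_jH\geq(u_i/u_j)\int r_j^2H$. By rearrangement and $r\geq\varphi$,
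$$\int r_j^2H=\E\, r(g_j)1_{U_j}\geq\int_{1-u_j}^1r(\Phi^{-1}(p))dp\geq\int_0^{u_j}I_1(p)dp\geq c\,u_j\omega(u_j).$$
This proves (i). Next, $\partial u_i/\partial\lambda_i=\sqrt2\,\E g_i1_{U_i}$, so \eqref{level} gives the first part of (ii). The second part follows by summing over $i$ and using Jensen's inequality.

For (iii), condition on a tie between the indices $i$ and $j$. This gives
$$A_{ij}=\varphi(\lambda_{ij})\,p,\qquad p=\E Z,\qquad Z=\prod_{k\neq i,j}\Phi\Big(\frac{g+\lambda_{ik}+\lambda_{jk}}{\sqrt2}\Big),$$
with $g$ standard normal. Since $B_{ijk}=-\partial A_{ij}/\partial\lambda_k$, the derivative formula and the sign of $B_{ijk}$ follow. Gaussian integration by parts and \eqref{level} give
$$\sum_{k\neq i,j}B_{ijk}=2\varphi(\lambda_{ij})\,\E gZ\leq2\sqrt2\,\theta(p)A_{ij}.$$
Finally, both $p$ and $\varphi(\lambda_{ij})$ are at least $A_{ij}\geq cu_*^2$. Hence $|\lambda_{ij}|+\theta(p)\leq C\theta(u_*)$.
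\end{proof}

\begin{lemma}[\textbf{Moments Control the Symmetric Difference}]\label{bathtub}
Let $\Omega$ have volumes $a$, let $v\in\V$, and let $S=S(v,\lambda(a))$. Then
$$\Big(\sum_i\gamma(\Omega_i\triangle S_i)\Big)^2\leq16\sqrt{\log(em)}\,\big(I(a)-\ip{z(\Omega)}v\big).$$
\end{lemma}
\begin{proof}
Put $l_i(x)=\ip{v_i}x+\lambda_i$, and let $\zeta(x)$ be the difference between the largest and the second largest of the $l_i(x)$. The set $B=\bigcup_i(\Omega_i\setminus S_i)$ has measure $\alpha=\frac12\sum_i\gamma(\Omega_i\triangle S_i)$. By \eqref{legendre},
$$I(a)-\ip zv=\sum_i\int_{\Omega_i}(\max_jl_j-l_i)\,d\gamma\geq\int_B\zeta\,d\gamma.$$
Lowering $\lambda_i$ lowers the $i$th volume. So Lemma \ref{areas}(ii) gives, for $\tau>0$,
$$\gamma(\zeta\leq\tau)=\sum_i\big(\partial_iF(\lambda)-\partial_iF(\lambda-\tau e_i)\big)\leq2\tau\sum_i\omega(a_i)\leq2\tau\sqrt{\log(em)}.$$
Thus $\int_B\zeta\,d\gamma\geq\int_0^\infty(\alpha-2\tau\sqrt{\log(em)})_+\,d\tau=\alpha^2/(4\sqrt{\log(em)})$.
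\end{proof}

\section{Second Variation of Polyhedral Partitions}\label{secvar}

In the next two lemmas, $b\in\R^m$, and $v_1,\ldots,v_m\in\R^{m-1}$ are affinely independent with sum zero and Gram matrix $G$. The map $Vx=(\ip{v_i}x)_i$ is an isomorphism from $\R^{m-1}$ to $E$. Let $\nu_{ij}$ be the measure $|v_{ij}|^{-1}\gamma(x)dx$ on the interface $\Sigma_{ij}$ of $S(v,b)$. Its mass is $w_{ij}$.

For a regular simplex, the first lemma is a case of the second variation stability of simplicial partitions \cite{MN,MX}. Its spherical analogue is the key estimate of \cite{Wan,LWXZ,Xu}. Our proof follows the $L_2$ method for matrix-valued log-concave weights \cite{Rau,Cor}.

\begin{lemma}[\textbf{Poincar\'e Inequality on the Interfaces}]\label{poincare}
Let $Y\colon\R^{m-1}\to\R^m$ be linear. Then
$$\min_{y\in\R^m}\sum_{i<j}\int(Y_{ij}-y_{ij})^2d\nu_{ij}\leq\sum_{i<j}w_{ij}\Big(|\nabla Y_{ij}|^2-\frac{\ip{\nabla Y_{ij}}{v_{ij}}^2}{|v_{ij}|^2}\Big).$$
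\end{lemma}
\begin{proof}
\textbf{Step 1: smooth weights.} Fix $\beta>0$. Let $p(x)$ be the probability vector with $p_i(x)$ proportional to $e^{\beta(\ip{v_i}x+b_i)}$. For $y,y'\in\R^m$, put $\bar y=y-\ip py\one$ and
$$\Cov(y,y')=\sum_ip_i\bar y_i\bar y_i'=\sum_{i<j}p_ip_jy_{ij}y'_{ij}.$$
Consider the Hilbert space of maps $Y\colon\R^{m-1}\to\R^m/\R\one$ with inner product $(Y,Z)=\int\Cov(Y,Z)d\gamma$ and norm $\|\cdot\|$. We claim that every smooth $Y$ with bounded gradient satisfies
\begin{equation}\label{smoothp}
\min_y\|Y-y\|^2\leq\|\nabla Y\|^2:=\sum_k\|\partial_kY\|^2.
\end{equation}

Let $l_k=\beta Ve_k$. With products of vectors taken coordinatewise, $\partial_kp=p\,\bar l_k$. So the formal adjoint of $\partial_k$ is $\partial_k^*Z=-\partial_kZ+x_kZ-\bar l_k\bar Z$. Modulo $\one$,
$$\partial_j\partial_k^*Z-\partial_k^*\partial_jZ=1_{\{j=k\}}Z+\Cov(l_j,l_k)Z+\Cov(l_j,Z)\,l_k.$$
Let $\mathcal L=\sum_k\partial_k^*\partial_k$. For $U$ smooth and compactly supported, and $Z_k=\partial_kU$, we get
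\begin{align*}
\|\mathcal LU\|^2&=\sum_{j,k}\|\partial_j\partial_kU\|^2+\|\nabla U\|^2\\
&\qquad+\int\sum_{j,k}\big(\Cov(l_j,l_k)\Cov(Z_j,Z_k)+\Cov(l_j,Z_k)\Cov(l_k,Z_j)\big)d\gamma.
\end{align*}
The last integrand is half the squared norm of the tensor $\sum_k(l_k\otimes Z_k+Z_k\otimes l_k)$, in the inner product induced by $\Cov$. Hence $\|\nabla U\|\leq\|\mathcal LU\|$, and
$$|(Y,\mathcal LU)|=\Big|\sum_k(\partial_kY,\partial_kU)\Big|\leq\|\nabla Y\|\,\|\mathcal LU\|.$$
To deduce \eqref{smoothp}, it remains to show that a map $Y_0$ orthogonal to every $\mathcal LU$ is constant. Such a map solves $\mathcal LY_0=0$ weakly. It is smooth, since the principal part of $\mathcal L$ is $-\Delta$. Testing the equation against $\chi^2Y_0$, for a cutoff function $\chi$, gives $\|\chi\nabla Y_0\|\leq2\sup|\nabla\chi|\,\|Y_0\|$. Letting $\chi\uparrow1$ with $\sup|\nabla\chi|\to0$ proves the claim.

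\textbf{Step 2: the limit $\beta\to\infty$.} The function $f_\beta(x)=\beta^{-1}\log\sum_ie^{\beta(\ip{v_i}x+b_i)}$ converges uniformly to $f_\infty(x)=\max_i(\ip{v_i}x+b_i)$. Choose $\xi_i$ with $V\xi_i=e_i-\one/m$. For $i\neq j$ we have $-\partial_{\xi_i}\partial_{\xi_j}f_\beta=\beta p_ip_j$, while the distribution $-\partial_{\xi_i}\partial_{\xi_j}f_\infty$ is $|v_{ij}|^{-1}$ times surface measure on $\Sigma_{ij}$. Integrating by parts twice, we find $\int\psi\,\beta p_ip_j\,d\gamma\to\int\psi\,d\nu_{ij}$ whenever $\psi$ and its derivatives have polynomial growth. Multiply \eqref{smoothp} by $\beta$ and pass to the limit. The minimum over $y$ also converges, since the limiting quadratic function of $y$ is strictly convex on $E$. So
\begin{equation}\label{fullp}
\min_y\sum_{i<j}\int(Y_{ij}-y_{ij})^2d\nu_{ij}\leq\sum_{i<j}\int|\nabla Y_{ij}|^2d\nu_{ij}
\end{equation}
for every smooth $Y$ whose derivatives of positive order are bounded.

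\textbf{Step 3: removing the normal derivative.} Let $Y$ be linear, and put $\alpha_{ij}=\alpha_{ji}=2\ip{\nabla Y_{ij}}{v_{ij}}/|v_{ij}|^2$. Apply \eqref{fullp} to
$$Y_i^\beta=Y_i+\beta^{-1}\sum_{k\neq i}\alpha_{ik}p_k.$$
As $\beta\to\infty$, $Y^\beta\to Y$ uniformly. The vectors $\beta^{-1}\nabla p_k=p_k(v_k-\sum_lp_lv_l)$ are uniformly bounded. At $\nu_{ij}$-almost every point they tend to $v_{ij}/4$ if $k=i$, to $-v_{ij}/4$ if $k=j$, and to $0$ otherwise. So $\nabla Y^\beta_{ij}\to\nabla Y_{ij}-\alpha_{ij}v_{ij}/2$, which is the component of $\nabla Y_{ij}$ orthogonal to $v_{ij}$. Dominated convergence finishes the proof.
\end{proof}

\begin{lemma}[\textbf{Second Variation in the Gram Matrix}]\label{curv}
For every symmetric matrix $K$,
$$Q(K):=\ip{\nabla D_KF_G}{(\nabla^2F_G)^{-1}\nabla D_KF_G}-D_K^2F_G\geq\sum_{i<j}w_{ij}\frac{K[ij]^2}{G[ij]}.$$
\end{lemma}
\begin{proof}
Both sides depend only on the restriction of the form $K$ to $E$. After rotating $\R^{m-1}$, we may therefore assume that $K=\sum_k\kappa_k\,l_k\otimes l_k$, where now $l_k=Ve_k$. Let $Y(x)=\sum_k\kappa_kx_kl_k$. Then $\ip{\nabla Y_{ij}}{v_{ij}}=K[ij]$.

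Replacing $b$ by $b+V\xi$ translates the cells by $-\xi$. So
$$\nabla^2F_G(b+V\xi)(y,y')=\sum_{i<j}y_{ij}y'_{ij}\int e^{\ip x\xi-|\xi|^2/2}d\nu_{ij}(x).$$
Differentiating at $\xi=0$ produces the factors $x_k$ and $x_kx_l-1_{\{k=l\}}$ under the integral. Hence
$$\ip{\nabla D_KF_G}y=\sum_{i<j}\int Y_{ij}y_{ij}\,d\nu_{ij},\qquad D_K^2F_G=\sum_{i<j}\int\big(Y_{ij}^2-|\nabla Y_{ij}|^2\big)d\nu_{ij}.$$
The minimum in Lemma \ref{poincare} therefore equals $\sum_{i<j}w_{ij}|\nabla Y_{ij}|^2-Q(K)$, and the result follows.
\end{proof}

Now let $\Omega$ be any partition of $\R^n$, with volumes $a$. By \eqref{hess}, there is a unique list $f=f(\Omega)$ of vectors with sum zero such that $z_i=\sum_{j\neq i}A_{ij}(a)f_{ij}$ for all $i$. For a simplicial partition, $f=v$. Define
$$d(\Omega)=\sum_{i<j}A_{ij}(a)\big(1-|f_{ij}|^2\big)=I(a)-\ip zf.$$
Expanding the square shows that, for every $v\in\V$,
\begin{equation}\label{split}
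2\big(I(a)-\ip zv\big)=d(\Omega)+\sum_{i<j}A_{ij}(a)|f_{ij}-v_{ij}|^2.
\end{equation}

\begin{lemma}[\textbf{Moment Inequality with Remainder}]\label{moment}
Every partition satisfies
$$d(\Omega)\geq\sum_{i<j}A_{ij}(a)\big(1-|f_{ij}|\big)^2.$$
\end{lemma}
\begin{proof}
Let $G_1$ be the matrix in Schoenberg's theorem for the list $f$, and let $G_2$ be the Gram matrix of $f$. For $0\leq\tau\leq1$, put
$$G(\tau)=\tfrac12(1-\tau)^2\,\mathrm{Id}+2\tau(1-\tau)G_1+\tau^2G_2,\qquad\psi(\tau)=\inf_b\big(F_{G(\tau)}(b)-\ip ab\big).$$
Then $G(\tau)[ij]=\sigma_{ij}^2$, where $\sigma_{ij}=1-\tau+\tau|f_{ij}|$ is affine in $\tau$. The function $\psi$ is continuous on $[0,1]$, because $F_G(b)$ is continuous in $G$ uniformly in $b$. It is smooth on $[0,1)$ by the implicit function theorem. At the minimizing $b$, \eqref{heat} and Lemma \ref{curv} give $\psi'=\sum_{i<j}w_{ij}\sigma_{ij}\sigma_{ij}'$ and
$$\psi''=\frac12D_{G''}F_G-\frac14Q(G')\leq\sum_{i<j}w_{ij}(\sigma_{ij}')^2-\frac14\sum_{i<j}w_{ij}\frac{(2\sigma_{ij}\sigma_{ij}')^2}{\sigma_{ij}^2}=0.$$
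So $\psi(1)\leq\psi(0)+\psi'(0)=\sum_{i<j}A_{ij}|f_{ij}|$. On the other hand, for every $b$,
$$\ip zf+\ip ab=\sum_i\int_{\Omega_i}(\ip{f_i}x+b_i)d\gamma\leq F_{G_2}(b).$$
Thus $\sum_{i<j}A_{ij}|f_{ij}|^2=\ip zf\leq\psi(1)\leq\sum_{i<j}A_{ij}|f_{ij}|$, which is equivalent to the assertion.
\end{proof}

\section{Heat Flow}\label{secheat}

Fix a partition $\Omega$ with volumes $a$ and $\delta=\delta(\Omega)<\infty$. For $0\leq t\leq1/2$ and $x\in\R^n$, put
$$s=1-t,\qquad\Omega^{t,x}=(\Omega-x)/\sqrt s,\qquad u_i(t,x)=\gamma(\Omega_i^{t,x})=\E1_{\Omega_i}(x+\sqrt sX).$$
Then $\D u=0$, where $\D=\partial_t+\frac12\Delta$. We regard $\lambda=\lambda(u)$, $A_{ij}=A_{ij}(u)$, $f=f(\Omega^{t,x})$ and $d=d(\Omega^{t,x})$ as functions of $(t,x)$. Since $z_i(\Omega^{t,x})=\sqrt s\,\nabla u_i$ and $\nabla u_i=\sum_{j\neq i}A_{ij}\nabla\lambda_{ij}$, we have
\begin{equation}\label{fl}
f_i=\sqrt s\,\nabla\lambda_i,\qquad d=I(u)-sq,\qquad\text{where}\quad q:=\sum_{i<j}A_{ij}|\nabla\lambda_{ij}|^2.
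\end{equation}

\begin{lemma}[\textbf{Bochner Inequality}]\label{bochner}
We have $\D[I(u)]=-q/2$, and
$$\D q\geq\sum_{i<j}A_{ij}\Big(|\nabla^2\lambda_{ij}|^2+\frac12|\nabla\lambda_{ij}|^4\Big).$$
\end{lemma}
\begin{proof}
In this proof, superscripts $k,l$ denote derivatives in $x_k,x_l$, and repeated superscripts are summed. Let $F_2,F_3,F_4$ be the derivatives of $F$ at $\lambda$, viewed as multilinear forms. Then $q=\ip{\lambda^k}{u^k}$, and the first identity follows from $\nabla I=-\lambda$ and $\D u=0$.

Put $\xi=-2\D\lambda$ and $K=\lambda^l\otimes\lambda^l$. Applying $\D$ to $u=\nabla F(\lambda)$ gives
$$F_2(\xi,\cdot)=F_3(\lambda^l,\lambda^l,\cdot).$$
In particular, $Q(K)=F_3(\lambda^k,\lambda^k,\xi)-F_4(\lambda^k,\lambda^k,\lambda^l,\lambda^l)$. Differentiate the last display in $x_k$, evaluate at $\lambda^k$, and sum over $k$. The result is
$$F_2(\xi^k,\lambda^k)=-Q(K)+2F_3(\lambda^{kl},\lambda^k,\lambda^l).$$
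Since $\D u^k=0$ and $u^{kl}=F_2(\lambda^{kl},\cdot)+F_3(\lambda^k,\lambda^l,\cdot)$,
$$\D q=-\frac12F_2(\xi^k,\lambda^k)+\ip{\lambda^{kl}}{u^{kl}}=\frac12Q(K)+F_2(\lambda^{kl},\lambda^{kl}).$$
Now use Lemma \ref{curv}, with $G[ij]=1$ and $K[ij]=|\nabla\lambda_{ij}|^2$.
\end{proof}

Write $\E_t\Psi=\E\Psi(t,\sqrt tX)$. The convolution of the Gaussian densities of variances $t$ and $s$ is $\gamma$. So Fubini's theorem and a change of variables give
\begin{equation}\label{mart}
\E_tP(\Omega^{t,x})=\sqrt s\,P(\Omega),\qquad\E_tz(\Omega^{t,x})=\sqrt s\,z(\Omega).
\end{equation}

\begin{lemma}[\textbf{Estimates at a Positive Time}]\label{time}
There is a universal $t_0\in(0,1/100]$ with the following property. For every $0<T\leq t_0$, there is $t\in[T/2,T]$ such that $\E_tI(u)\geq\sqrt s\,I(a)$ and
$$\E_td\leq\frac{C\delta}T,\qquad\E_t\sum_{i<j}A_{ij}\Big(|\nabla f_{ij}|^2+(1-|f_{ij}|^2)^2\Big)\leq\frac{C\delta}{T^2}.$$
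\end{lemma}
\begin{proof}
We first justify differentiating under $\E_t$. For $s\geq1/2$, all derivatives of $u$ are bounded. The inequality $|y-x|^2\leq2|y|^2+2|x|^2$ in the heat kernel gives $u_*\geq c_\Omega e^{-2|x|^2}$. By Lemma \ref{areas}(i), $(\nabla^2F)^{-1}$ has operator norm at most $Cu_*^{-2}$. So $I(u)$, $q$, and their derivatives of order at most two are bounded by $C_\Omega e^{N|x|^2}$. Here $c_\Omega,C_\Omega$ depend on $\Omega,m,n$, but $N$ is universal. Hence $\frac d{dt}\E_t\Psi=\E_t\D\Psi$ for $\Psi=I(u)$ and $\Psi=q$, on a universal interval $[0,t_0]$.

Let $J(t)=s^{-1/2}\E_tI(u)$ and $H(t)=s^{1/2}\E_td$. By Lemma \ref{moment}, $H\geq0$. By \eqref{fl} and Lemma \ref{bochner},
\begin{align}
J'&=\frac H{2s^2},\label{first}\\
H'&=-\frac1{2\sqrt s}\E_t\big(I(u)-2sq+2s^2\D q\big)\leq-\frac12\E_t\sum_{i<j}A_{ij}\Big((1-|f_{ij}|^2)^2+|\nabla f_{ij}|^2\Big),\label{second}
\end{align}
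where we used $1/2\leq s\leq1$. So $J$ is nondecreasing and $H$ is nonincreasing. In particular, $J(t)\geq J(0)=I(a)$. Theorem \ref{mn} applied to each $\Omega^{t,x}$, together with \eqref{mart}, gives $J(t)\leq P(\Omega)$. Therefore
$$\delta\geq J(t)-J(0)\geq tH(t)/2.$$
This bounds $\E_td$ for all $t\in[T/2,T]$. It also gives $\int_{T/2}^T(-H')\leq H(T/2)\leq4\delta/T$. So $-H'(t)\leq8\delta/T^2$ for some $t\in[T/2,T]$, and \eqref{second} applies.
\end{proof}

\section{Finding the Simplex}\label{secfind}

We begin with a finite-dimensional fact. Its proof adapts the argument of Powers and St{\o}rmer \cite{PS} for square roots of operators.

\begin{lemma}[\textbf{Rigidity of the Regular Simplex}]\label{gram}
Let $\omega_1,\ldots,\omega_m\geq\omega_*>0$, let $y_1,\ldots,y_m\in\R^n$, and put $\Gamma=\sum_{i<j}\omega_i\omega_j(|y_{ij}|-1)^2$. Then there are $v\in\V$ and $x_0\in\R^n$ with
$$\sum_i\omega_i|y_i-v_i-x_0|^2\leq C\Gamma/\omega_*.$$
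\end{lemma}
\begin{proof}
Translate so that $\sum_i\omega_iy_i=0$. Let $Y$ be the matrix with columns $\sqrt{\omega_i}\,y_i$, let $G=Y^TY$, and let $\Pi$ be the orthogonal projection onto $(\sqrt{\omega_1},\ldots,\sqrt{\omega_m})^\perp$. Then
$$G=\Pi G\Pi=-\tfrac12\Pi\big(\sqrt{\omega_i\omega_j}\,|y_{ij}|^2\big)_{i,j}\Pi.$$
The same construction for a regular simplex with unit edges gives $G_0=\frac12\Pi\operatorname{diag}(\omega_i)\Pi\geq\frac12\omega_*\Pi$. So $G-G_0=\Pi(H+H')\Pi$, where $H+H'$ has zero diagonal and off-diagonal entries $\frac12\sqrt{\omega_i\omega_j}(1-|y_{ij}|^2)$. We put the entries with $|y_{ij}|\leq2$ in $H$, and the others in $H'$. Then $|H|^2\leq5\Gamma$. The trace norm of $H'$ is at most the sum of the absolute values of its entries, which is at most $3\Gamma/\omega_*$.

Let $\xi$ be a unit eigenvector of $\sqrt G-\sqrt{G_0}$ in the range of $\Pi$, with eigenvalue $\mu$. Then
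$$|\ip\xi{(H+H')\xi}|=|\mu|\,\ip\xi{(\sqrt G+\sqrt{G_0})\xi}\geq|\mu|\max\big(|\mu|,\sqrt{\omega_*/2}\big).$$
Hence $\mu^2\leq8\ip\xi{H\xi}^2/\omega_*+2|\ip\xi{H'\xi}|$. Summing over an orthonormal eigenbasis gives $|\sqrt G-\sqrt{G_0}|^2\leq C\Gamma/\omega_*$.

Since $n\geq m-1$, we can write $Y=U\sqrt G$, where $U$ is an isometry from the range of $\Pi$ into $\R^n$. The matrix $U\sqrt{G_0}$ has Gram matrix $G_0$. So its columns are $\sqrt{\omega_i}(v_i+x_0)$ for some $v\in\V$ and $x_0\in\R^n$. Finally, $|Y-U\sqrt{G_0}|=|\sqrt G-\sqrt{G_0}|$.
\end{proof}

We return to the partition $\Omega$. Put
$$\ell=\log(e/a_*),\qquad T=\eta/\ell,\qquad\kappa=\delta/T,$$
where $0<\eta\leq t_0$ is a universal constant to be chosen in Section \ref{secmain}. Until then, no constant depends on $\eta$. Note that $1\leq\ell\leq1/a_*$ and $m\leq1/a_*$.

Fix $t$ from Lemma \ref{time}. From now on, we substitute $x=\sqrt tX$, we regard $u,\lambda,A_{ij},f,d$ as functions of $X$, and \emph{we take gradients with respect to $X$}. Define
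$$W_1=\sum_{i<j}A_{ij}|\nabla f_{ij}|^2,\qquad W_2=\sum_{i<j}A_{ij}(1-|f_{ij}|^2)^2,\qquad\rho=\sqrt{t/s}\leq\sqrt{2\eta/\ell}.$$
The substitution multiplies squared gradients by $t$. So Lemma \ref{time} reads
\begin{equation}\label{energy}
\E d+\E W_1\leq C\kappa,\qquad\E W_2\leq C\kappa/T.
\end{equation}
Also $|\nabla u_i|=\rho\,|z_i(\Omega^{t,x})|\leq\sqrt2\rho\,\omega(u_i)$ by \eqref{level}. Together with \eqref{fl}, this gives
\begin{equation}\label{grads}
\nabla\lambda_i=\rho f_i,\qquad|\nabla[\theta(u_i)]|\leq\rho.
\end{equation}
Finally, $t\leq1/(100\ell)$, so \eqref{hyper} with $p=\pm8$ gives $\E(u_i/a_i)^{\pm8}\leq a_i^{-80t}\leq3$. Therefore
\begin{equation}\label{ratio}
\E R_i^8\leq6,\qquad\text{where}\quad R_i:=\max(u_i/a_i,a_i/u_i).
\end{equation}

\begin{lemma}[\textbf{Median Estimate}]\label{median}
There is $v\in\V$ such that the function
$$h=\sum_{i<j}A_{ij}|f_{ij}-v_{ij}|^2$$
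satisfies $h\leq C\kappa/a_*$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
Put $\omega_i=\omega(a_i)$. Then $a_i\leq\omega_i\leq a_i\sqrt\ell$ and $\min_i\omega_i=a_*\sqrt\ell$. The monotonicity of $\omega$ and $\theta$ gives $R_i^{-1}\leq\omega(u_i)/\omega_i\leq R_i$. By Lemma \ref{areas},
\begin{equation}\label{compare}
A_{ij}\geq\frac c{R_iR_j}\max\Big(\frac{\omega_i\omega_j}{\sqrt\ell},\,a_ia_j\Big),\qquad\sum_{j\neq i}A_{ij}\leq2R_i\omega_i.
\end{equation}
In particular, $\E A_{ij}^{-1}\leq C\sqrt\ell/(\omega_i\omega_j)$. Since $d\geq0$, we have $|f_{ij}|^2\leq I(u)/A_{ij}$, so $y=\E f$ exists. By \eqref{pisier} and the Cauchy--Schwarz inequality,
$$(|y_{ij}|-1)^2\leq\Big(\E|f_{ij}-y_{ij}|+\E\big||f_{ij}|-1\big|\Big)^2\leq\frac{C\sqrt\ell}{\omega_i\omega_j}\,\E A_{ij}\Big(|\nabla f_{ij}|^2+(|f_{ij}|-1)^2\Big).$$
Multiply by $\omega_i\omega_j$ and sum. Lemma \ref{moment} and \eqref{energy} give $\Gamma\leq C\sqrt\ell\,\kappa$ in Lemma \ref{gram}. So there are $v\in\V$ and $x_0$ with $\sum_i\omega_i|y_i-v_i-x_0|^2\leq C\kappa/a_*$.

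We have $h\leq2h_1+2h_2$, where
$$h_1=\sum_{i<j}A_{ij}|y_{ij}-v_{ij}|^2,\qquad h_2=\sum_{i<j}A_{ij}|f_{ij}-y_{ij}|^2.$$
By \eqref{compare}, $h_1\leq4\sum_iR_i\omega_i|y_i-v_i-x_0|^2$. So $\E h_1\leq C\kappa/a_*$.

For $h_2$, we use the following Euclidean norm on lists $g$ of vectors with sum zero:
$$\|g\|_a^2=\sum_{i<j}a_ia_j|g_{ij}|^2=\sum_ia_i\Big|g_i-\sum_ja_jg_j\Big|^2.$$
Let $R=\max_iR_i$, so that $\E R^8\leq6m$. By \eqref{compare},
$$cR^{-2}\|g\|_a^2\leq\sum_{i<j}A_{ij}|g_{ij}|^2\leq4R\sqrt\ell\,\|g\|_a^2.$$
Applying \eqref{pisier} in this norm gives $\E\|f-y\|_a\leq C\,\E(R\sqrt{W_1})\leq Cm^{1/8}\sqrt\kappa$. By Markov's inequality, with probability at least $1/2$ we have simultaneously
$$h_1\leq C\kappa/a_*,\qquad R\leq Cm^{1/8},\qquad\|f-y\|_a\leq Cm^{1/8}\sqrt\kappa.$$
On this event, $h_2\leq Cm^{3/8}\sqrt\ell\,\kappa\leq C\kappa/a_*$.
\end{proof}

\section{Proof of Main Theorem}\label{secmain}

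It remains to pass from the median of $h$ to its mean. Differentiating the weights $A_{ij}$ produces the unbounded factor $\theta(u_*)$. The next lemma lets us divide by it.

\begin{lemma}[\textbf{Weighted Isoperimetric Inequality}]\label{cheeger}
There is a universal $c_0>0$ with the following property. Let $\Lambda\colon\R^n\to[1,\infty)$ be $c_0$-Lipschitz, with $\E e^{\Lambda^2}\leq11$. Let $h$ be smooth and bounded, and suppose $\gamma(h>\mu)\leq1/2$. Then
$$\E h\leq\mu+C\,\E\frac{|\nabla h|}\Lambda.$$
\end{lemma}
\begin{proof}
Let $B\subseteq\R^n$ have measure $0<p\leq1/2$. By Jensen's inequality and Gaussian isoperimetry,
$$\E\Lambda1_B\leq p\sqrt{\log(11/p)}\leq C_1I_1(p)\leq C_1P(B,B^c),$$
with $C_1$ universal. Apply this to the sets $\{g>\tau\}$, $\tau>0$, where $g=(h-\mu)_+/\Lambda$. The coarea formula gives
$$\E(h-\mu)_+=\E\Lambda g\leq C_1\E|\nabla g|\leq C_1\E\frac{|\nabla h|}\Lambda+C_1c_0\,\E(h-\mu)_+.$$
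Take $c_0=1/(2C_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $P(\Omega)<\infty$. Take $v$ and $h$ from Lemma \ref{median}. Since $d\geq0$, we have $h\leq4I(u)$, so $h$ is bounded. Define
$$\Lambda=\max\big(1,\theta(u_*)/\sqrt\ell\big).$$
By \eqref{grads}, $\Lambda$ is $\sqrt{2\eta}$-Lipschitz. By Jensen's inequality and \eqref{ratio},
$$\E e^{\Lambda^2}\leq e+\Big(e\sum_i\E u_i^{-1}\Big)^{1/\ell}\leq e+(2e/a_*^2)^{1/\ell}\leq e+e^2\leq11.$$

Next we estimate $\nabla h$. Put $\zeta_{ij}=|f_{ij}-v_{ij}|$, so that $|f_{ij}|\leq1+\zeta_{ij}$. By Lemma \ref{areas}(iii) and \eqref{grads},
$$|\nabla A_{ij}|\leq\rho\,|\lambda_{ij}|A_{ij}(1+\zeta_{ij})+\rho\sum_{k\neq i,j}B_{ijk}(1+\zeta_{ik}+\zeta_{jk}).$$
Multiply by $\zeta_{ij}^2$ and sum. We use $\zeta_{ij}^2\zeta_{ik}\leq\zeta_{ij}^3+\zeta_{ik}^3$, the symmetry of $B_{ijk}$ in its three indices, and the bound in Lemma \ref{areas}(iii). This gives
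$$\sum_{i<j}|\nabla A_{ij}|\,\zeta_{ij}^2\leq C\rho\,\theta(u_*)\sum_{i<j}A_{ij}(\zeta_{ij}^2+\zeta_{ij}^3).$$
If $\zeta_{ij}\leq3$, then $\zeta_{ij}^3\leq3\zeta_{ij}^2$. Otherwise $|f_{ij}|\geq2$, and $\zeta_{ij}^3\leq(|f_{ij}|+1)^3\leq3(1-|f_{ij}|^2)^2$. Also $\rho\,\theta(u_*)\leq\sqrt{2\eta}\,\Lambda$. Bounding the remaining part of $\nabla h$ by the Cauchy--Schwarz inequality, we get
$$|\nabla h|\leq C\sqrt\eta\,\Lambda\,(h+W_2)+2\sqrt{hW_1}.$$
If $\sqrt{2\eta}\leq c_0$, Lemmas \ref{median} and \ref{cheeger} now give
$$\E h\leq\frac{C\kappa}{a_*}+C_2\sqrt\eta\,(\E h+\E W_2)+\frac14\E h+C\,\E W_1,$$
where $C_2$ is universal and independent of $\eta$. Fix $\eta\leq t_0$ so that $\sqrt{2\eta}\leq c_0$ and $C_2\sqrt\eta\leq1/4$. By \eqref{energy} and $\ell\leq1/a_*$,
\begin{equation}\label{mean}
\E h+\E d\leq C\delta\Big(\frac\ell{a_*}+\ell^2\Big)\leq\frac{C\delta\ell}{a_*}.
\end{equation}

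Apply \eqref{split} to each partition $\Omega^{t,x}$ and take expectations. By \eqref{mart} and Lemma \ref{time},
$$\E h+\E d=2\,\E I(u)-2\sqrt s\,\ip{z(\Omega)}v\geq2\sqrt s\,\big(I(a)-M(\Omega)\big).$$
Since $s\geq1/2$ and $\ell\leq C\log(1/a_*)$, this inequality and \eqref{mean} prove \eqref{maineq}.

Finally, let $\epsilon_0=ca_*/\log(1/a_*)$ be the coefficient in \eqref{maineq}, and let $\epsilon<\epsilon_0$. Then
$$P(\Omega)+\epsilon M(\Omega)-(1+\epsilon)I(a)\geq(\epsilon_0-\epsilon)\big(I(a)-M(\Omega)\big).$$
The left side vanishes for simplicial partitions. By Lemma \ref{bathtub}, the right side is positive for all other partitions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
By \eqref{div}, the left side of \eqref{normals} equals $2\delta(\Omega)+2(I(a)-M(\Omega))$. So \eqref{normals} follows from \eqref{maineq}. Lemma \ref{bathtub} and \eqref{maineq} give \eqref{measure}.
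\end{proof}

\begin{proof}[Proof of Corollary \ref{equal}]
By symmetry, every $A_{ij}(a)$ equals $A=2I(a)/(m(m-1))$. So $z_i=mAf_i$ and $\sum_i|z_i|^2=mA\ip zf$. Hence
$$\sum_i|z_i(S)|^2-\sum_i|z_i(\Omega)|^2=\frac{2I(a)}{m-1}\,d(\Omega).$$
This is nonnegative by Lemma \ref{moment}. If it is zero, then $f\in\V$ and $\ip zf=I(a)$, so $\Omega$ is simplicial by Lemma \ref{bathtub}. By \eqref{split} and \eqref{maineq}, $d(\Omega)\leq2(I(a)-M(\Omega))\leq Cm\log m\cdot\delta(\Omega)$. Since $I(a)\leq\sqrt{\log(em)}$, the upper bound follows. The statement about minimizers follows as in Theorem \ref{main}.
\end{proof}

\section{Optimality}\label{secopt}

\begin{proof}[Proof of Theorem \ref{opt}(i)]
Let $S=S(v,\lambda(a))$. Choose coordinates $x=(y,x_n)$ with $v_{21}=e_n$, so that $\Sigma_{12}\subseteq\{x_n=\lambda_{12}\}$. Choose a ball $B\subseteq\R^{n-1}$ and a cylinder $Z=B\times(\lambda_{12}-\epsilon,\lambda_{12}+\epsilon)$ on whose closure the first two affine functions in \eqref{cones} strictly exceed all the others. Let $\psi\in C_0^\infty(B)$ be nonzero, with Gaussian mean zero. For small $|\tau|$, define $\Omega^\tau$ by replacing the interface in $Z$ with the graph
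\begin{equation}\label{bump}
\Phi(x_n)=\Phi(\lambda_{12})+\tau\psi(y).
\end{equation}
The volumes do not change. The function $P(\Omega^\tau)$ is smooth in $\tau$ and minimal at $0$, so $\delta(\Omega^\tau)=O(\tau^2)$.

Let $S^\tau=S(v^\tau,\lambda(a))$ minimize $\sum_i\gamma(\Omega_i^\tau\triangle S_i^\tau)$ over $v^\tau\in\V$. The set $\V$ is compact, and a simplicial partition determines its list $v$. So $v^\tau\to v$ as $\tau\to0$. For small $|\tau|$, the partition $S^\tau$ therefore divides $Z$ between its first two cells along the graph of an affine function of $y$. The graph \eqref{bump} is $x_n=\lambda_{12}+\tau\psi(y)/\varphi(\lambda_{12})+O(\tau^2)$, and $\psi$ has positive distance in $L_1(B)$ from the affine functions. Hence
$$\liminf_{\tau\to0}\frac1{|\tau|}\sum_i\gamma(\Omega_i^\tau\triangle S_i^\tau)>0.$$
This excludes every exponent smaller than $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{opt}(ii)]
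Let $m=2k$, and let $y_1,\ldots,y_m$ be the vectors $\pm e_1/\sqrt2,\ldots,\pm e_k/\sqrt2$. Let $\Omega_i$ be the set where $\ip{y_i}x$ is largest. These sets have equal volumes. Opposite cells meet in codimension $k\geq2$, and all other pairs have $|y_{ij}|=1$ and $N_{ij}=-y_{ij}$. So \eqref{div} and \eqref{legendre} give
$$P(\Omega)=\ip zy=\frac1{\sqrt2}\E\max_{i\leq k}|g_i|,\qquad I(a)=\frac1{\sqrt2}\E\max_{i\leq2k}g_i,$$
where the $g_i$ are independent standard normals. In particular, $P(\Omega)\geq c\sqrt{\log m}$.

By symmetry, $z_i=P(\Omega)y_i/k$. For $v\in\V$, each pair of opposite cells $i,j$ contributes $\ip{z_i}{v_{ij}}\leq P(\Omega)/(k\sqrt2)$ to $\ip zv$. Hence $M(\Omega)\leq P(\Omega)/\sqrt2$, and $P(\Omega)-M(\Omega)\geq c\sqrt{\log m}$.

On the other hand, $0\leq\Phi^2-(2\Phi-1)_+\leq(1-\Phi)^2$. Substituting $p=1-\Phi$,
$$\sqrt2\,\delta(\Omega)=\int_\R\big(\Phi^{2k}-(2\Phi-1)_+^k\big)\leq k\int_\R\Phi^{m-2}(1-\Phi)^2\leq Cm\int_0^1\frac{p(1-p)^{m-3}}{\theta(p)}dp.$$
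The range $p\leq m^{-1/2}$ contributes at most $Cm^{-2}(\log m)^{-1/2}$ to the last integral, and the remaining range contributes at most $e^{-(m-3)/\sqrt m}$. So $\delta(\Omega)\leq C/(m\sqrt{\log m})$.

By \eqref{div}, the left side of \eqref{normals} is at least $c\sqrt{\log m}\geq c\,m\log m\cdot\delta(\Omega)$ for every $v\in\V$. For large $m$, the same holds for $I(a)-M(\Omega)=P(\Omega)-M(\Omega)-\delta(\Omega)$.
\end{proof}

\section{A Closing Remark}\label{secclose}

We explain why Corollary \ref{equal} cannot extend to other volumes. The obstruction is a first variation argument of the kind used by Heilman, Mossel and Neeman \cite{HMN} for noise stability.

\begin{lemma}
Let $m\geq3$ and $\epsilon>0$. If a simplicial partition minimizes $P+\epsilon\sum_i|z_i|^2$ among partitions with volumes $a$, then $a_1=\cdots=a_m$.
\end{lemma}
\begin{proof}
Apply the perturbation \eqref{bump}. At $\tau=0$ the derivative of $P$ vanishes, and the derivative of $\sum_i|z_i|^2$ is
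$$2\int_B\ip{z_1-z_2}{(y,\lambda_{12})}\,\psi(y)\,d\gamma(y).$$
This must vanish for all $\psi\in C_0^\infty(B)$ of mean zero. So $z_1-z_2$ is parallel to $v_{12}$. Now $z_i=\sum_{k\neq i}A_{ik}v_{ik}$, and the $v_k$ are affinely independent. Comparing coefficients of $v_3$ gives $A_{13}=A_{23}$. By \eqref{mills} and the strict monotonicity of $r$, this forces $\lambda_1=\lambda_2$, and so $a_1=a_2$. The same argument applies to every pair of indices.
\end{proof}

\end{document}
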